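\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Atplus}{\widetilde{\mathbf{A}}^+}
\newcommand{\Etplus}{\widetilde{\mathbf{E}}^+}
\newcommand{\Bplus}{\mathbf{B}^+}
\newcommand{\BdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\Eunr}{E^{\mathrm{unr}}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Log}{Log}
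\DeclareMathOperator{\Frac}{Frac}

\title{A short proof of Poyeton's criterion for Lubin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Poyeton has characterized the commuting pairs of $p$-adic power series that are semiconjugate to endomorphisms of a Lubin--Tate group. We prove his criterion without ramification theory, fields of norms or canonical Cohen rings. The period of the dynamical system is shown to be a constant times a power of a Lubin--Tate period, and the isogeny is read off from this identity. A separate elementary argument proves Lubin's conjecture when the iterates of the noninvertible series have simple roots.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Fix a finite extension $K$ of $\Qp$, and write $\OO_K$, $\mm_K$ and $k_K$ for its ring of integers, maximal ideal and residue field. We call $(P,U)$ a \emph{commuting pair} if $P,U\in T\OO_K\ps{T}$ satisfy $P\circ U=U\circ P$, if $P'(0)\in\mm_K$ and $P\not\equiv 0 \bmod \mm_K$, and if $U'(0)$ is a unit which is not a root of unity. Lubin \cite{Lub94} suggested that every such pair is accounted for by a formal group. One way of making this precise is the following.

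\begin{conj}\label{conj}
For every commuting pair $(P,U)$, there are a finite extension $E/K$, a formal group $S$ over $\OO_E$, endomorphisms $P_S,U_S$ of $S$ and a nonzero $h\in T\OO_E\ps{T}$ such that
\begin{equation}\label{semiconj}
P\circ h=h\circ P_S \qquad\text{and}\qquad U\circ h=h\circ U_S.
\end{equation}
\end{conj}

The series $h$ is called an isogeny \cite{Li97}. Cases of the conjecture are treated in \cite{Li96,Sar05,Ber17,Spe18,Ber19,Deb26}, among other papers. The subject of this note is the main theorem of Poyeton's paper \cite{Poy23}.

\begin{theo}[Poyeton]\label{main}
Let $(P,U)$ be a commuting pair. The equations \eqref{semiconj} have a solution over a finite extension of $K$, with $h\neq0$ and with $S$ a Lubin--Tate group defined over the integers of a subfield of that extension, if and only if both of the following hold.
\begin{enumerate}
\item For some $V\in T\OO_K\ps{T}$ commuting with $P$ and some $d\geq1$, the series $Q=V\circ P$ is congruent to $T^{p^d}$ modulo $\mm_K$.
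\item There are a finite extension $E/K$ and a sequence $(\alpha_n)_{n\geq0}$, with $\alpha_0\neq0$, $Q(\alpha_0)=0$ and $Q(\alpha_{n+1})=\alpha_n$, such that $E(\alpha_n)/E$ is Galois for all $n\geq1$.
\end{enumerate}
\end{theo}

Here Lubin--Tate groups include the relative ones of de Shalit \cite{dS85}. This is necessary. The argument of \cite{Poy23} also produces a relative group, and its last step replaces that group with a classical one. Remark \ref{relative} shows that this cannot always be done over a finite extension. It can be done over the completion of an unramified extension (remark \ref{classical}).

The proof in \cite{Poy23} first shows that the tower of the $E(\alpha_n)$ is strictly APF. It then uses the field of norms to identify a certain ring of periods with a power series ring, so that the Galois group acts by power series. The results of \cite{Poy22} and local class field theory identify the tower, and the isogeny comes from the canonical Cohen ring of Cais and Davis \cite{CD15}.

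Two observations let us omit these steps. Let $w$ be the lift of $(\alpha_n)$ to Witt vectors, and let $t=\Log(w)$, where $\Log$ is Lubin's logarithm. The first observation is that the conjugates of $w$ need not be expressed as power series in $w$. A dimension count shows that the relevant ones are \emph{integral} over $\OO_E\ps{w}$. Frobenius splits any such relation into homogeneous parts, so the corresponding conjugates of $t$ are proportional to $t$. This leads to an identity $t=c\,t_F^m$, where $t_F$ is the period of a Lubin--Tate group $S$. The second observation is that this identity gives a formula for the isogeny, of the shape $\Log^{-1}(c\log_S^m)$, whose coefficients can be proved integral one at a time. From $p$-adic Hodge theory we need only the classical facts listed in \S\ref{periods}.

The closest earlier argument is Berger's \cite{Ber16}, on which \cite{Poy22} and \cite{Poy23} build. It identifies the tower when $Q$ is a polynomial and the $\alpha_n$ are uniformizers. We take from it the ring $R$ of proposition \ref{finite}, the twists of $t$ by $\Gal(E/\Qp)$, the approximation argument in proposition \ref{twist}, and the idea of defining a subfield $F$ by the vanishing of these twists. Comparing $t$ with the period of a known formal group is Specter's strategy in height one over $\Zp$ \cite{Spe18}. Lemma \ref{lift} is due to Colmez \cite{Col02}, and lemma \ref{ideal} is a Lubin--Tate version of a result of Fontaine \cite[\S5.1]{Fon94}. We give proofs of all these steps.

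We also prove a case of the conjecture that requires neither (1) nor (2). It plays no part in the proof of theorem \ref{main}.

\begin{theo}\label{simple}
Let $(P,U)$ be a commuting pair such that the roots of all iterates of $P$ are simple. Then $P$ and $U$ are endomorphisms of a formal group over $\OO_K$.
\end{theo}

This is the form of Lubin's conjecture considered in \cite{Sar05}. To our knowledge it was known only in special cases, most recently in height one \cite{Deb26}.

\subsection*{Organization of the note}
Sections \ref{periods} and \ref{dynamics} collect standard material, and section \ref{necessity} shows that (1) and (2) are necessary. Their sufficiency takes three sections: we study the conjugates of $t$ in section \ref{conjugates}, prove that $t=c\,t_F^m$ in section \ref{comparison}, and construct $h$ in section \ref{isogeny}. Theorem \ref{simple} is proved in section \ref{simpleroots}.

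\section{Period rings}\label{periods}

Let $E$ be a finite extension of $\Qp$, with uniformizer $\pi$, residue field $k$ of cardinality $q$ and absolute Galois group $\G_E$. We normalize the valuation of $\Cp$ by $v(\pi)=1$, and denote reduction modulo $\pi$ by a bar. Let $\Eunr$ be the maximal unramified extension of $E$, and $\breve E$ its completion. For the following constructions, see \cite{Fon94} and \cite{Col02}.

The ring $\Etplus=\varprojlim_{x\mapsto x^q}\OO_{\Cp}/\pi$ is a perfect complete valuation ring. For $x=(x_n)_{n\geq0}$ in $\Etplus$, we have $x_n=0$ if and only if $v(x)\geq q^n$, and otherwise $v(x)=q^nv(x_n)$.

The ring $\Atplus=\OO_E\otimes_{W(k)}W(\Etplus)$ is a $\pi$-adically separated and complete domain containing $\OO_{\breve E}$, and $\Atplus/\pi=\Etplus$. It has commuting $\OO_E$-linear actions of $\G_E$ and of an automorphism $\phi$ lifting $x\mapsto x^q$. Fontaine's map $\theta:\Atplus\to\OO_{\Cp}$ is a $\G_E$-equivariant morphism of $\OO_{\breve E}$-algebras. Its kernel is generated by $\omega=[\tilde\pi]-\pi$, where $\tilde\pi\in\Etplus$ satisfies $\theta([\tilde\pi])=\pi$. We put $\theta_n=\theta\circ\phi^{-n}$, so that $\overline x=(\theta_n(x)\bmod\pi)_{n\geq0}$.

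Let $\Bplus=E\otimes_{W(k)[1/p]}\mathbf{B}^+_{\mathrm{cris}}$. We have $\Atplus\subset\Bplus\subset\BdR^+$, and $\BdR^+$ is a complete discrete valuation ring with uniformizer $\omega$ and residue map $\theta$. Let $x\in\Atplus$ satisfy $v(\overline x)>0$. Then $A(x)$ converges in $\Atplus$ if $A\in\OO_E\ps{T}$, and in $\Bplus$ if $A\in E\ps{T}$ converges on the open unit disk. If $\theta(x)=0$, then every $A\in\breve E\ps{T}$ can be evaluated at $x$ in $\BdR^+$. These evaluations agree whenever several are defined.

Suppose that $E/\Qp$ is Galois, and let $\phi_p$ be the Frobenius of $W(\Etplus)$. We denote by $\Sigma$ the monoid of the operators
\[
\sigma=\tau\otimes\phi_p^s,\qquad \tau\in\Gal(E/\Qp),\quad s\geq0,\quad \tau\text{ acts on }k\text{ by }x\mapsto x^{p^s}.
\]
The letters $\tau$ and $s$ will always denote the components of $\sigma$. These operators are continuous automorphisms of $\Atplus$ and continuous injective endomorphisms of $\Bplus$. They preserve $\Eunr$ and $\breve E$, they commute with $\G_E$ and with $\phi\in\Sigma$, and $\overline{\sigma x}=\overline x^{\,p^s}$. Two elements of $\Sigma$ with the same $\tau$ differ by a power of $\phi$.

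\begin{theo}[Fontaine]\label{fontaine}
An element of $\Frac\Bplus$ that is algebraic over $\breve E$ lies in $\breve E$. In particular, if it is algebraic over $E$, then it lies in $\Eunr$.
\end{theo}

This follows from the injectivity of $M\otimes_{\breve E}\Bplus\to\BdR$ for $M/\breve E$ finite \cite[\S4]{Fon94}.

\begin{theo}[Tate, Sen]\label{tatesen}
Let $\psi:\G_E\to E^\times$ be a character. Suppose that for each $\tau\in\Gal(E/\Qp)$ there is $y_\tau\in\Cp^\times$ with $g(y_\tau)=\tau(\psi(g))y_\tau$ for all $g\in\G_E$. Then $\psi$ is trivial on an open subgroup of the inertia group. Moreover, the elements of $\BdR$ fixed by such a subgroup are algebraic over $\breve E$.
\end{theo}

The first assertion says that a $\Cp$-admissible character is potentially unramified \cite{Tat67,Sen73}. The second is the equality $\BdR^{\G_M}=M$ for $M/\breve E$ finite \cite{Tat67,Fon94}.

\section{Dynamical systems and Lubin--Tate groups}\label{dynamics}

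All points and roots are taken in the open unit disk of $\Cp$. We use the following consequences of Weierstrass preparation and division. A nonzero $A\in\OO_E\ps{T}$ has finitely many roots, all algebraic over $E$. If $A/\pi^a$ is integral of finite Weierstrass degree $n$, then $v(A(x))=a+nv(x)$ whenever $v(x)$ is small enough. If moreover $a=0$ and $A(0)=0$, then every fiber of $A$ has $n$ points counted with multiplicity, and $1,T,\dots,T^{n-1}$ is a basis of $\OO_E\ps{T}$ over $\OO_E\ps{A}$.

\begin{prop}[{\cite[Prop. 1.2, 1.3 and 2.2]{Lub94}}]\label{log}
Let $A\in T\OO_E\ps{T}$ with $0\neq A'(0)\in\mm_E$. There is a unique $\Log_A\in T+T^2E\ps{T}$ such that $\Log_A\circ A=A'(0)\Log_A$, and it converges on the open unit disk. A series $W$ without constant term commutes with $A$ if and only if $\Log_A\circ W=W'(0)\Log_A$.
\end{prop}

This applies to the series $P$ of a commuting pair. Indeed, if $P$ vanishes to order $n$ at $0$, then $U'(0)^n=U'(0)$, so $n=1$. Consequently the series commuting with $P$ commute with each other, and the nonzero ones have a nonzero derivative at $0$.

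Let $Q\equiv T^{p^d}\bmod\pi$ with $d\geq1$. For points of the disk, for power series and for elements of $\Atplus$ alike, we have
\begin{equation}\label{contract}
x\equiv y\bmod\pi^j\quad\Longrightarrow\quad Q(x)\equiv Q(y)\bmod\pi^{j+1}\qquad(j\geq1).
\end{equation}

\begin{lemm}\label{rigid}
Let $Q,Q_1,h_1,h_2\in T\OO_{\breve E}\ps{T}$, with $Q\equiv Q_1\equiv T^{p^d}\bmod\pi$ and $Q\circ h_i=h_i\circ Q_1$ for $i=1,2$. If $h_1\equiv h_2\bmod\pi$, then $h_1=h_2$.
\end{lemm}

\begin{proof}
If $\pi^j$ divides $h_1-h_2$, then $\pi^{j+1}$ divides $(h_1-h_2)\circ Q_1$ by \eqref{contract}. As $\overline{Q}_1\neq0$, it divides $h_1-h_2$.
\end{proof}

Let $F$ be a finite extension of $\Qp$, with uniformizer $\varpi$ and residue field of cardinality $q_F$. Let $r\geq1$, and let $L/F$ be the unramified extension of degree $r$. To each $\xi\in\varpi^r\OO_F^\times$ is attached a formal $\OO_F$-module $S_\xi$ over $\OO_L$, which we call a \emph{Lubin--Tate group}. The classical groups of \cite{LT65} are those with $r=1$. We use the following properties (\cite{dS85} and \cite[Ch. I, \S1]{dS87}).
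\begin{itemize}
\item The endomorphisms of $S_\xi$ are the series $[a]=aT+\cdots$ with $a\in\OO_F$, and $[\xi]$ reduces to $T^{q_F^r}$.
\item The torsion points are the roots of the logarithm $\log_{S_\xi}$, and they form a module isomorphic to $F/\OO_F$. The group $\G_L$ acts on them through a character $\chi:\G_L\to\OO_F^\times$, which is surjective on inertia.
\item The groups $S_\xi$ and $S_\varpi$ are isomorphic over $\OO_{\breve F}$.
\end{itemize}

\section{Series semiconjugate to Lubin--Tate endomorphisms}\label{necessity}

In this section we assume that \eqref{semiconj} holds over $\OO_E$, with $S=S_\xi$, $P_S=[a]$ and $h=cT^m+\cdots$, where $c\neq0$. We may take $E/K$ Galois.

Comparing leading terms gives $a^m=P'(0)$, so $0\neq a\in\mm_F$. The series $A=\Log_P\circ h\circ\log_S^{-1}$ satisfies $A(aT)=a^mA(T)$, hence
\begin{equation}\label{logh}
\Log_P\circ h=c\cdot(\log_S)^m.
\end{equation}
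Moreover $\overline h\neq0$: if $\pi^j$ divides $h$ with $j\geq1$, then $\pi^{j+1}$ divides $P\circ h=h\circ[a]$, and therefore divides $h$.

\begin{lemm}\label{descend}
For $\epsilon\in\chi(\G_E)$, there is $W\in T\OO_E\ps{T}$ commuting with $P$ such that $W\circ h=h\circ[\epsilon]$.
\end{lemm}

\begin{proof}
Let $n$ be the Weierstrass degree of $h$. Write $\epsilon=\chi(g)$ and $h\circ[\epsilon]=\sum_{i<n}T^i\cdot(W_i\circ h)$ with $W_i\in\OO_E\ps{T}$. Let $y$ be the image under $h$ of a torsion point. By \eqref{logh}, every $x\in h^{-1}(y)$ is torsion, so
\[
\sum_{i<n}W_i(y)x^i=h([\epsilon]x)=h(gx)=g(y).
\]
There are infinitely many such $y$, and all but finitely many have $n$ distinct preimages. Hence $W_i=0$ for $i\geq1$, and we take $W=W_0$. By \eqref{logh} we have $\Log_P\circ W=\epsilon^m\Log_P$, so $W$ commutes with $P$.
\end{proof}

\begin{prop}\label{necessary}
Conditions (1) and (2) of theorem \ref{main} hold.
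\end{prop}

\begin{proof}
Since $\chi(\G_E)$ has finite index in $\OO_F^\times$, we can write $\xi^i=\epsilon a^j$ with $i,j\geq1$ and $\epsilon\in\chi(\G_E)$. After raising this equality to a power, $[\xi^i]$ reduces to $T^{p^d}$ with $p^d$ a power of $q$. Take $W$ as in lemma \ref{descend}, and put $V=W\circ P^{\circ(j-1)}$ and $Q=V\circ P$. Then $Q\circ h=h\circ[\xi^i]\equiv h^{p^d}\bmod\pi$, so $\overline Q=T^{p^d}$.

For $\tau\in\Gal(E/K)$, the conjugate series $Q^\tau$ commutes with $P$, hence with $Q$, and $Q^\tau\equiv Q\bmod\pi$. Lemma \ref{rigid} gives $Q^\tau=Q$, so $V^\tau=V$. This proves (1).

Choose generators $x_n$ of the modules $S[\xi^{in}]$ with $[\xi^i]x_{n+1}=x_n$. Then $Q(h(x_{n+1}))=h(x_n)$ and $h(x_0)=0$, and only finitely many $h(x_n)$ vanish. Discarding those leaves a sequence as in (2), because the extensions $E(x_n)/E$ are abelian.
\end{proof}

\begin{rema}\label{relative}
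Theorem \ref{main} would be false if only classical groups were allowed. Let $p$ be odd, $F=\Qp$ and $\xi=p^p(1+p)$. The endomorphisms $P=[\xi]$ and $U=[1+p]$ of $S_\xi$ satisfy (1) and (2). Suppose that \eqref{semiconj} holds over a finite extension $E$ for a classical group $S_\varpi$, attached to any field. The left side of \eqref{logh} has finitely many multiple roots, so $m=1$ and $h$ is a homomorphism $S_\varpi\to S_\xi$. Thus $S_\varpi$ has height one and $\varpi\in p\Zp^\times$. If $p^{pr}$ is a power of $q$, then $h\circ[\xi^r]=[\xi^r]\circ h\equiv h\circ[\varpi^{pr}]\bmod\pi$, which forces $\xi^r=\varpi^{pr}$. Then $\log(1+p)=p\log(\varpi/p)\in p^2\Zp$, a contradiction.
\end{rema}

\section{The period of a consistent sequence}\label{conjugates}

In this section $E/\Qp$ is Galois, and $Q\in T\OO_E\ps{T}$ satisfies $\overline Q=T^q$ and $\lambda:=Q'(0)\neq0$. We write $\Log=\Log_Q$. We fix a sequence $(\alpha_n)_{n\geq0}$ with $Q(\alpha_{n+1})=\alpha_n$, now indexed so that $\alpha_0=0$ and $\alpha_1\neq0$.

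\begin{lemm}[{\cite[Lemme 9.3]{Col02}}]\label{lift}
There is a unique $w\in\Atplus$ such that $\theta_n(w)=\alpha_n$ for all $n$ and $\phi(w)=Q(w)$. Moreover $0<v(\overline w)<\infty$.
\end{lemm}

\begin{proof}
We must have $\overline w=(\alpha_n\bmod\pi)_n$. By \eqref{contract}, the map $x\mapsto Q(\phi^{-1}x)$ is a $\pi$-adic contraction of the set of lifts of this element, so it has a unique fixed point $w$. Then $Q(\theta_{n+1}w)=\theta_n(w)$ and $\theta_n(w)\equiv\alpha_n\bmod\pi$ for all $n$, so $\theta_n(w)=\alpha_n$ by \eqref{contract}. We have $v(\overline w)>0$ since $\alpha_0=0$. Finally, $\overline w=0$ would give $w=0$ and $\alpha_1=0$.
\end{proof}

The \emph{period} of $(\alpha_n)$ is $t=\Log(w)\in\Bplus$. It satisfies $\phi(t)=\lambda t$ and $\theta(t)=0$. It is nonzero, since $t/w$ is a unit of $\BdR^+$.

\begin{prop}\label{finite}
Let $E'/E$ be finite. The ring
\[
R=\{x\in\Atplus:\ \theta_n(x)\in E'(\alpha_n)\text{ for all }n\geq0\}
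\]
is a finitely generated $\OO_E\ps{w}$-module.
\end{prop}

\begin{proof}
We have $R\cap\pi\Atplus=\pi R$, so $R/\pi$ is a subring of $\Etplus$. Let $x_1,\dots,x_r\in R/\pi$ be linearly independent over the complete field $k(\!(\overline w)\!)$. By equivalence of norms, there is a constant $C$ such that $v(\sum a_ix_i)\leq\min v(a_i)+C$ for all $a_i\in k(\!(\overline w)\!)$. The elements $\overline w^jx_i$ with $j\geq0$ and $jv(\overline w)+C<q^n$ therefore have $k$-linearly independent images under
\[
\theta_n:R/\pi\longrightarrow\OO_{E'(\alpha_n)}/\pi.
\]
The target has dimension $[E'(\alpha_n):E]\leq[E':E]q^n$. Letting $n\to\infty$, we get $r\leq[E':E]v(\overline w)$.

Thus $R/\pi$ lies in the ring of integers of a finite extension of $k(\!(\overline w)\!)$, and so is finite over $k\ps{\overline w}$. Since $R$ is $\pi$-adically separated and $\OO_E\ps{w}$ is $\pi$-adically complete, lifts of generators of $R/\pi$ generate $R$.
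\end{proof}

\begin{prop}\label{proportional}
Let $\gamma$ be an element of $\G_E$ or of $\Sigma$. Suppose that $\theta(\gamma w)=0$ and that $\gamma w$ is integral over $\OO_E\ps{w}$. Then $\gamma t\in\Eunr\cdot t$.
\end{prop}

\begin{proof}
Let $\tau$ be the automorphism of $E$ induced by $\gamma$. Put $t_1=\gamma t=\Log^\tau(\gamma w)$ and $\lambda_1=\tau(\lambda)$, so that $\phi(t_1)=\lambda_1t_1$. Take a monic $G\in\OO_E\ps{X}[Y]$ with $G(w,\gamma w)=0$, and expand it as
\[
G(X,Y)=\sum_{i,j\geq0}c_{ij}\Log(X)^i\Log^\tau(Y)^j,
\]
with $c_{ij}\in E$ not all zero. For $n\geq0$, the elements $\phi^nw=Q^{\circ n}(w)$ and $\phi^n\gamma w=(Q^\tau)^{\circ n}(\gamma w)$ lie in $\ker\theta$. In $\BdR^+$, the relation $G(\phi^nw,\phi^n\gamma w)=0$ therefore reads
\[
\sum_{i,j\geq0}(\lambda^i\lambda_1^j)^n\,c_{ij}\,t^it_1^j=0.
\]
Modulo any power of $\omega$ this sum is finite. By Vandermonde's determinant, for each $\mu\in E^\times$ the partial sum
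\[
\sum_{\lambda^i\lambda_1^j=\mu}c_{ij}\,t^it_1^j
\]
vanishes modulo every power of $\omega$, so it is zero. As $v(\lambda_1)=v(\lambda)>0$, all of its terms have the same degree $i+j=v(\mu)/v(\lambda)$. For a suitable $\mu$, we have thus found a nonzero homogeneous polynomial over $E$ that vanishes at $(t,t_1)$. So $t_1/t$ is algebraic over $E$, and theorem \ref{fontaine} applies.
\end{proof}

The next corollary is the only place where the Galois hypothesis in (2) is used.

\begin{coro}\label{eta}
If all the $E(\alpha_n)/E$ are Galois, there is a character $\eta:\G_E\to E^\times$ such that $g(t)=\eta(g)t$.
\end{coro}

\begin{proof}
We have $\theta_n(gw)=g(\alpha_n)\in E(\alpha_n)$, so $g(t)/t\in\Eunr$ by propositions \ref{finite} and \ref{proportional}. This quotient is fixed by $\phi$, hence lies in $E$.
\end{proof}

\begin{prop}\label{twist}
Let $\sigma\in\Sigma$ satisfy $\theta(\sigma t)=0$. Then $\theta(\phi^j\sigma w)=0$ for all large $j$, and $\sigma t\in\Eunr\cdot t$.
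\end{prop}

\begin{proof}
The points $\theta(\phi^j\sigma w)=(Q^\tau)^{\circ j}(\theta\sigma w)$ are roots of $\Log^\tau$ and tend to $0$, so they vanish for large $j$. Replacing $\sigma$ with $\phi^j\sigma$ only multiplies $\sigma t$ by $\tau(\lambda)^j$, so we may assume that $\theta(\sigma w)=0$.

We now argue as in \cite{Ber16}. The points $\beta_n=\theta_n(\sigma w)$ satisfy
\[
\beta_0=0,\qquad Q^\tau(\beta_{n+1})=\beta_n,\qquad\beta_n\equiv\alpha_n^{p^s}\bmod\pi.
\]
They are algebraic over $E$, and $v(\beta_n)=q^{-n}p^sv(\overline w)$ for large $n$. As this tends to $0$, there are integers $r,n_0\geq0$ such that $v((Q^\tau)'(\beta_n))\leq r$ for $n>n_0$.

Put $E'=E(\beta_{n_0})$. We show by induction that $\beta_n\in E'(\alpha_{n+r})$. This is clear for $n\leq n_0$. Let $n>n_0$, and let $g\in\G_E$ fix $E'(\alpha_{n+r})$, so that $g$ fixes $\beta_{n-1}$. We have $g\beta_{n+r}\equiv\beta_{n+r}\bmod\pi$, so $\delta=g\beta_n-\beta_n$ is divisible by $\pi^{r+1}$ by \eqref{contract}. On the other hand
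\[
0=Q^\tau(\beta_n+\delta)-Q^\tau(\beta_n)\in\delta\cdot\big((Q^\tau)'(\beta_n)+\delta\OO_{\Cp}\big).
\]
Hence $\delta=0$, which completes the induction.

It follows that $\phi^r\sigma w$ belongs to the ring $R$ of proposition \ref{finite}. We conclude by applying proposition \ref{proportional} to $\phi^r\sigma$.
\end{proof}

\begin{coro}\label{subfield}
There is a subfield $F$ of $E$ containing $\Qp$ such that, for $\sigma\in\Sigma$, we have $\theta(\sigma t)=0$ if and only if $\tau\in\Gal(E/F)$. Moreover $\lambda^N\in F$ for some $N\geq1$.
\end{coro}

\begin{proof}
The condition $\theta(\sigma t)=0$ depends only on $\tau$, and holds for $\tau=1$. By proposition \ref{twist} it is equivalent to $\sigma t\in\Eunr\cdot t$, so it is stable under composition. It therefore defines a subgroup $\Gal(E/F)$ of $\Gal(E/\Qp)$. For $\tau$ in this subgroup, the nonzero element $\sigma t/t$ of $\Eunr$ is fixed by a power of $\phi$, while $\phi$ multiplies it by $\tau(\lambda)/\lambda$. So $\tau(\lambda)/\lambda$ is a root of unity.
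\end{proof}

\section{Comparison with a Lubin--Tate period}\label{comparison}

We keep the notation of \S\ref{conjugates}, and assume in this section and the next that all the $E(\alpha_n)/E$ are Galois. Let $F$ be given by corollary \ref{subfield}, and let $\Sigma_F$ be the set of $\sigma\in\Sigma$ with $\tau\in\Gal(E/F)$. Let $e$ and $f$ be the ramification index and the residue degree of $E/F$, so that $v(\varpi)=e$ and $q=q_F^f$.

Let $\ell\in F\ps{T}$ be the logarithm of the classical group $S_\varpi$. Choose generators $u_n$ of the modules $S_\varpi[\varpi^n]$ with $[\varpi]u_{n+1}=u_n$. Lemma \ref{lift}, whose proof works over any base field, lifts this sequence to an element $u$ of $\OO_F\otimes_{W(k_F)}W(\Etplus)\subset\Atplus$. By uniqueness, $g(u)=[\chi(g)](u)$ for $g\in\G_E$. Hence $t_F=\ell(u)$ satisfies $g(t_F)=\chi(g)t_F$.

If $\sigma\in\Sigma_F$, then $p^s=q_F^i$ for some $i\geq0$, and we have $\sigma u=[\varpi^i](u)$ and $\sigma t_F=\varpi^it_F$. Each $i$ occurs for exactly $e$ elements $\sigma$. Since $v(u_n)=e/(q_F^{n-1}(q_F-1))$ for $n\geq1$, we get
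\begin{equation}\label{count}
v(\overline u)=\frac{e\,q_F}{q_F-1}=\sum_{\sigma\in\Sigma_F}p^{-s}.
\end{equation}

\begin{lemm}\label{ideal}
The ideal $I=\{x\in\Atplus:\theta(\sigma x)=0\text{ for all }\sigma\in\Sigma_F\}$ is generated by $u$. Moreover, $u$ and $t_F$ are uniformizers of $\BdR^+$.
\end{lemm}

\begin{proof}
The kernel of $\theta\circ\sigma$ is generated by $\omega_\sigma=\sigma^{-1}(\omega)$, and $v(\overline{\omega}_\sigma)=p^{-s}$. For $\sigma'\neq\sigma$, the element
\[
\theta(\sigma'\omega_\sigma)=\theta\big([\tilde\pi^{p^{s'-s}}]\big)-\tau'\tau^{-1}(\pi)
\]
is nonzero. Indeed, if $s'\neq s$ its two terms have different valuations, and if $s'=s$ then $\tau'\tau^{-1}$ is a nontrivial element of inertia, so it moves $\pi$.

An element $x\in I$ is therefore divisible by every finite product of distinct $\omega_\sigma$ with $\sigma\in\Sigma_F$, and \eqref{count} gives $v(\overline x)\geq v(\overline u)$. We can thus write $x=uy+\pi x'$, and $x'\in I$ because $u\in I$. Iterating, we find $x\in u\Atplus$.

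Finally, $u/\omega$ is killed by $\theta\circ\sigma$ for all $\sigma\neq1$ in $\Sigma_F$, but does not lie in $I=u\Atplus$. So $\theta(u/\omega)\neq0$.
\end{proof}

\begin{theo}\label{power}
We have $t=c\,t_F^m$ for some $m\geq1$ and $c\in\breve E^\times$. Moreover $\lambda/\varpi^{fm}$ is a unit.
\end{theo}

\begin{proof}
Let $m$ be the valuation of $t$ in $\BdR^+$, and let $c=t/t_F^m\in\Frac\Bplus$. We claim that $\sigma c$ is a unit of $\BdR^+$ for every $\sigma\in\Sigma$.

If $\sigma\in\Sigma_F$, then $\sigma$ multiplies both $t$ and $t_F$ by nonzero elements of $\Eunr$, and the claim follows from lemma \ref{ideal}. If $\sigma\notin\Sigma_F$, then $\theta(\sigma t)\neq0$, and we must check that $\theta(\sigma t_F)\neq0$. Otherwise proposition \ref{twist}, applied to $[\varpi^f]$ and $(u_{fn})_n$, would give $\sigma t_F\in\Eunr\cdot t_F$. Then $\tau$ would fix the image under $\chi$ of the inertia group of $E$. This image is open in $\OO_F^\times$, so $\tau$ would fix $F$. This proves the claim.

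By corollary \ref{eta}, we have $g(c)=\psi(g)c$ with $\psi=\eta\chi^{-m}$. Theorem \ref{tatesen}, applied with $y_\tau=\theta(\sigma c)$, shows that $c$ is algebraic over $\breve E$. So $c\in\breve E$ by theorem \ref{fontaine}, and $\lambda/\varpi^{fm}=\phi(c)/c$ is a unit.
\end{proof}

\section{Construction of the isogeny}\label{isogeny}

By proposition \ref{twist} and the finiteness of $\Gal(E/F)$, there is $j\geq0$ such that $w'=\phi^j(w)$ lies in $I$. We have $\Log(w')=c'\ell(u)^m$ with $c'=\lambda^jc$. Define
\[
h_0(T)=\Log^{-1}\big(c'\ell(T)^m\big)=\sum_{i\geq0}a_iT^i\in\breve E\ps{T}.
\]
This series is nonzero and has no constant term.

\begin{prop}\label{integral}
The coefficients of $h_0$ lie in $\OO_{\breve E}$.
\end{prop}

\begin{proof}
Let $\sigma\in\Sigma_F$. We have $\Log^\tau(\sigma w')=\sigma(c')\ell(\sigma u)^m$, and both $\sigma w'$ and $\sigma u$ lie in $\ker\theta$. We can therefore invert $\Log^\tau$ in $\BdR^+$, and obtain
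\begin{equation}\label{expansion}
\sigma w'=\sum_{i\geq0}\sigma(a_i)(\sigma u)^i.
\end{equation}
Suppose that $a_0,\dots,a_{n-1}\in\OO_{\breve E}$ and that $w'=\sum_{i<n}a_iu^i+u^nx$ with $x\in\Atplus$, as is the case for $n=0$. Applying $\sigma$ and comparing with \eqref{expansion}, we get $\theta(\sigma x)=\sigma(a_n)$ for every $\sigma\in\Sigma_F$. The case $\sigma=1$ shows that $a_n\in\OO_{\breve E}$. Then $x-a_n\in I=u\Atplus$ by lemma \ref{ideal}, which gives our hypothesis for $n+1$.
\end{proof}

Let $N$ be as in corollary \ref{subfield}. Put $\xi=\lambda^N\in F$, $S=S_\xi$ and $M=Nm$, and let $E_1/E$ be the unramified extension of degree $M$. By theorem \ref{power} we have $\xi\in\varpi^{fM}\OO_F^\times$. So $S$ is defined over the integers of a subfield of $E_1$, and $[\xi]$ reduces to $T^{q^M}$.

\begin{prop}\label{rational}
There is $h\in T\OO_{E_1}\ps{T}$ with $\overline h\neq0$, such that $Q^{\circ M}\circ h=h\circ[\xi]$ and $\Log\circ h=c_1\cdot(\log_S)^m$ for some constant $c_1\neq0$.
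\end{prop}

\begin{proof}
Let $\vartheta:S\to S_\varpi$ be an isomorphism over $\OO_{\breve F}$, and put $h=h_0\circ\vartheta\in T\OO_{\breve E}\ps{T}$. The second identity holds by construction, and it implies the first because $\lambda^M=\xi^m$. Lemma \ref{rigid}, applied to $h$ and $0$, shows that $\overline h\neq0$.

Reducing the first identity gives $\overline h(T)^{q^M}=\overline h(T^{q^M})$. The series obtained by applying $\phi^M$ to the coefficients of $h$ is thus congruent to $h$, and it satisfies the first identity as well. By lemma \ref{rigid} it equals $h$, so $h$ has coefficients in $\OO_{E_1}$.
\end{proof}

\begin{prop}\label{endos}
If $W\in T\OO_E\ps{T}$ commutes with $Q$, then $W\circ h=h\circ[a]$ for some $a\in\OO_F$.
\end{prop}

\begin{proof}
Choose generators $x_n$ of the modules $S[\xi^n]$ with $[\xi]x_{n+1}=x_n$, and let
\[
Z_n=\{a\in\OO_F:\ h([a]x_n)=W(h(x_n))\}.
\]
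These sets are compact, and applying $Q^{\circ M}$ shows that $Z_{n+1}\subset Z_n$.

Let us check that $Z_n$ is nonempty for large $n$. Since $\overline h\neq0$, there is a point $y$ with $h(y)=W(h(x_n))$. Applying $\Log$ gives $\log_S(y)^m=W'(0)\log_S(x_n)^m=0$, so $y$ is torsion. If $y$ were not an $\OO_F$-multiple of $x_n$, we would have $x_n=[b]y$ with $b\in\mm_F$, and so $v(y)<v(x_n)$. For large $n$ this gives $v(h(y))<v(h(x_n))\leq v(W(h(x_n)))$, which is absurd.

Hence there is $a\in\bigcap_nZ_n$. The series $W\circ h-h\circ[a]\in\OO_{E_1}\ps{T}$ vanishes at all the $x_n$, so it is zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The two conditions are necessary by proposition \ref{necessary}. Assume that they hold. As noted after proposition \ref{log}, we have $Q'(0)\neq0$, and $Q$ commutes with $P$ and $U$.

Condition (2) remains true when $E$ is enlarged. We may therefore assume that $E/\Qp$ is Galois and that $q=p^{dr}$ for some $r\geq1$. Replace $Q$ with $Q^{\circ r}$, and $(\alpha_n)$ with the sequence $0,\alpha_{r-1},\alpha_{2r-1},\dots$. We are then in the setting of \S\S\ref{conjugates}--\ref{isogeny}. Proposition \ref{rational} provides $h$ over the finite extension $E_1$ of $K$, and proposition \ref{endos}, applied to $P$ and to $U$, provides $P_S$ and $U_S$.
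\end{proof}

\begin{rema}\label{classical}
Composing with $\vartheta^{-1}$ shows that \eqref{semiconj} also holds for the classical group $S_\varpi$ and the series $h_0\in T\OO_{\breve E}\ps{T}$.
\end{rema}

\section{The case of simple roots}\label{simpleroots}

We now prove theorem \ref{simple}, using only \S\ref{dynamics}. Let $(P,U)$ be as in its statement, let $\pi$ be a uniformizer of $K$, and write $\Log=\Log_P$. The following lemma is essentially contained in \cite{Lub94}.

\begin{lemm}\label{unit}
We have $\Log'\in1+T\OO_K\ps{T}$, and $\overline U$ has infinite order under composition.
\end{lemm}

\begin{proof}
By the chain rule, $U$ permutes the finitely many roots of $P'$. Such a root $x$ is thus fixed by some $U^{\circ r}$, and so are the points $P^{\circ n}(x)$. These tend to $0$ and $U^{\circ r}$ has finitely many fixed points, so $P^{\circ n}(x)=0$ for some $n\geq1$. Then $x$ is a multiple root of $P^{\circ n}$, which is excluded. So $P'$ has no roots, and $A=P'/P'(0)$ lies in $1+T\OO_K\ps{T}$. From $\Log'=A\cdot(\Log'\circ P)$ we get $\Log'=\prod_{n\geq0}A\circ P^{\circ n}$, whence the first assertion.

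Suppose that $\pi^j$ divides $U^{\circ r}-T$, with $j,r\geq1$. Since $P'\equiv0\bmod\pi$, the series $(U^{\circ r}-T)\circ P=P\circ U^{\circ r}-P$ is divisible by $\pi^{j+1}$. As $\overline P\neq0$, so is $U^{\circ r}-T$. By induction $U^{\circ r}=T$, which is impossible.
\end{proof}

\begin{proof}[Proof of theorem \ref{simple}]
The series $P$ and $U$ are endomorphisms of the formal group $S(X,Y)=\Log^{-1}(\Log X+\Log Y)$ over $K$, and we must show that $S$ is integral. Replacing $U$ with an iterate, we assume that $U'(0)\equiv1\bmod\pi$. As in \cite{Li96} and \cite{Ber19}, write $S=\sum_{j\geq0}s_j(X)Y^j$. We have $s_0=X$ and $s_1=1/\Log'\in\OO_K\ps{X}^\times$. For $j\geq2$ we have $s_j(0)=0$, because $S(0,Y)=Y$.

Suppose that some $s_j$ is not integral, and take $j\geq2$ minimal. The identity $\partial_YS=\Log'(Y)\,s_1(X)\,\partial_XS$ shows that $js_j$ is integral. So there is $a\geq1$ such that $z=\pi^as_j$ is integral and $\overline z\neq0$. The coefficients of $Y$ and of $Y^j$ in $U(S(X,Y))=S(U(X),U(Y))$ give
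\[
U'\cdot s_1=U'(0)\cdot(s_1\circ U),\qquad U'\cdot s_j-U'(0)^j\cdot(s_j\circ U)\in\OO_K\ps{X}.
\]
Multiply the second relation by $\pi^a$, reduce both modulo $\pi$, and divide one by the other. We find that $H=\overline z/\overline s_1$ satisfies $H\circ\overline U=H$. But $H$ is a nonzero element of $Xk_K\ps{X}$, so $k_K(\!(X)\!)$ is a finite extension of $k_K(\!(H)\!)$. Substitution of $\overline U$ is an automorphism of this extension, hence has finite order. This contradicts lemma \ref{unit}.
\end{proof}

\end{document}
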